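\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\E{\mathbf{E}}
\def\CB{\mathcal{B}}
\def\CC{\mathcal{C}}
\def\CP{\mathcal{P}}
\def\CR{\mathcal{R}}
\def\CZ{\mathcal{Z}}
\def\N{\mathcal{N}}
\def\K{\mathscr{K}}
\def\eps{\varepsilon}
\def\scal#1{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Response theory to all orders for dissipative stochastic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
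Hairer and Majda gave conditions under which the invariant measure of a stochastic system has one derivative with respect to a parameter. We prove response to every order for smooth dissipative systems in finite or infinite dimension. No spectral gap is assumed: it suffices that the Malliavin derivative almost surely has dense range and that the invariant measure is unique at the reference parameter. Observables of class $\CC^{k-1,1}$ then have a $\CC^k$ response. In particular, the invariant measure of the two-dimensional Navier--Stokes equations with four randomly forced modes depends smoothly on the viscosity, the mean force and the noise amplitudes. Examples show that the regularity asked of the observables is optimal, and that the response need not be analytic.
\end{abstract}

\section{Introduction}

Response theory predicts how the stationary statistics of a system change with a parameter, using only the unperturbed dynamics. For stochastic systems, Hairer and Majda \cite[Theorem~2.3]{HM} justified the first-order prediction. They showed that if the Markov operator $\CP_{a_0}$ has a spectral gap in a weighted $\CC^1$ space, then, under natural differentiability and moment assumptions, $a\mapsto\scal{\phi,\mu_a}$ is differentiable at $a_0$ for $\phi$ in that space. Their framework allows hypoelliptic stochastic PDEs, for which such a gap comes from \cite{HM08}.

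Later, Carigi, Kuna and Br\"ocker \cite{CKB} treated H\"older observables for moderately degenerate stochastic PDEs. They obtained linear response to forces in the range of the noise, and H\"older continuity for other forces. Non-autonomous systems are considered in \cite{GaLu}. Higher-order response is known in various finite-dimensional settings, see for instance \cite{GL,GS,Fu}. The perturbation scheme of Gou\"ezel and Liverani \cite{GL} produces derivatives of any order once the resolvent is controlled on a whole scale of spaces. To our knowledge, neither such control nor a general response theorem beyond first order is available for hypoelliptic stochastic PDEs.

The purpose of this article is to provide both. Our main result, Theorem~\ref{thm:main}, gives a $\CC^k$ response for every $k$. In the hypoelliptic case it needs no quantitative bound on the Malliavin matrix, and the observable may have one continuous derivative fewer than the response. It rests on the observation that the Markov operator is then \emph{compact} on weighted $\CC^k$ spaces, even in infinite dimension. We also show that, for smooth dissipative systems, the gradient bound used in \cite{HM} to obtain a spectral gap already implies response to all orders. For the polynomial SDEs of \cite[Theorem~4.4]{HM}, we replace $\CC^1$ by $\CC^k$ for all $k$ and remove the controllability assumption. One might hope to go on to analyticity, but we show that this fails within the same class of equations.

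Several ideas are borrowed. Compensating a variation of the initial condition by a variation of the noise is the method of Hairer and Mattingly \cite{HM06}. That compactness and a dense range can replace quantitative Malliavin estimates was used to prove mixing by Kuksin, Nersesyan and Shirikyan \cite{KNS} for bounded noise, and by Liu and Lu \cite{LL} for white noise; see also \cite{LLL}. The passage from resolvent bounds to derivatives follows \cite{HM,GL}. What we add is the estimate on derivatives of arbitrary order in Lemma~\ref{lem:key}, and its consequences.

Section~\ref{sec:main} states and proves the main theorem. Section~\ref{sec:domain} relates it to the criterion of \cite{HM} and shows that its hypotheses are sharp. Sections~\ref{sec:SDE} and~\ref{sec:NS} treat polynomial SDEs and the Navier--Stokes equations.

\section{Main result}\label{sec:main}

Let $\CB$ be a separable Hilbert space, compactly embedded in a Banach space $\CB_0$. (In finite dimension, take $\CB=\CB_0$.) Let $A\subset\R^m$ be open, let $k\ge1$, and let $w$ be a random element of a separable Banach space $\Omega$. We are given a $\CC^k$ map
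\[
\Phi\colon A\times\CB_0\times\Omega\to\CB ,
\]
typically the time-one solution map of an equation driven by $w$. We study the Markov operators $\CP_a\phi(x)=\E\phi(\Phi(a,x,w))$ on $\CB$. The symbol $D^j\Phi$ denotes derivatives in $(a,x)\in\R^m\times\CB_0$, and $\partial^\alpha$ denotes derivatives in $a$.

Fix a continuous, weakly lower semicontinuous function $V\colon\CB\to[1,\infty)$ that is bounded on bounded sets and tends to infinity with $\|x\|$. Let $\CC^j_V$ be the Banach space of $\CC^j$ functions on $\CB$ with
\[
\|\phi\|_j=\max_{i\le j}\sup_{x\in\CB}\frac{\|D^i\phi(x)\|}{V(x)}<\infty .
\]
Our first assumption expresses dissipativity.

\begin{assumption}\label{ass:lyap}
Set $K=1+\sum_{j=1}^k\|D^j\Phi\|$. There exist $p>2$ and $\theta<1$ such that, locally uniformly in $a$,
\[
\bigl(\E\, (V(\Phi)K^k)^p\bigr)^{1/p}\le C\,V(x)^\theta,\qquad x\in\CB .
\]
\end{assumption}

Next, fix a countable, possibly empty, set $\mathcal H\subset\Omega$ with the following property. For each $h\in\mathcal H$ one can write $w=w'+\vartheta h$, where $\vartheta$ is a real random variable that has a density and is independent of $w'$. For Brownian motion we take an orthonormal basis of the Cameron--Martin space. Let $\CR(a,x,w)\subset\CB$ be the closed span of the directional derivatives $\partial_h\Phi(a,x,w)$, $h\in\mathcal H$, and put
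\[
\kappa(a,x,w)=\sup_{\xi\in\CB,\ \|\xi\|\le1}\dist\bigl(D_x\Phi\,\xi,\CR\bigr).
\]
Thus $\kappa$ measures the part of the Jacobian that the noise cannot compensate. We call the system \emph{hypoelliptic} if, for each $(a,x)\in A\times\CB$, one has $\CR=\CB$ almost surely. In that case $\kappa=0$ and the next assumption holds automatically.

\begin{assumption}\label{ass:contr}
There is $\gamma<1$ such that, at $a=a_0$, one has $\E\bigl(V(\Phi)\kappa^j\bigr)\le\gamma V(x)$ for all $x\in\CB$ and $1\le j\le k$.
\end{assumption}

\begin{assumption}\label{ass:irred}
The supports of any two invariant probability measures of $\CP_{a_0}$ intersect.
\end{assumption}

\begin{remark}\label{rem:supp}
Assumption~\ref{ass:irred} is implied by uniqueness of the invariant measure. It also holds if $\supp\CP_{a_0}(x,\cdot)$ meets $\supp\CP_{a_0}(y,\cdot)$ for all $x,y$. Indeed, by continuity of $\Phi$, the support of an invariant measure contains $\supp\CP_{a_0}(x,\cdot)$ whenever it contains $x$.
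\end{remark}

Finally, let $\widehat\CC^k_V$ be the set of pointwise limits of bounded sequences in $\CC^k_V$.

\begin{remark}\label{rem:lip}
Say that $\phi$ is \emph{of class $\CC^{k-1,1}$ with growth $g$} if, on each centred ball of radius $R$, the derivatives $\phi,\dots,D^{k-1}\phi$ and the Lipschitz constant of $D^{k-1}\phi$ are bounded by $g(R)$. If $g(\|x\|+1)\le CV(x)$, then $\phi\in\widehat\CC^k_V$. To see this, compose $\phi$ with the projection onto the first $n$ vectors of an orthonormal basis and mollify at scale $1/n$ in these variables.
\end{remark}

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{ass:lyap}--\ref{ass:irred}, there is a neighbourhood $A_0$ of $a_0$ such that, for $a\in A_0$, the operator $\CP_a$ has a unique invariant probability measure $\mu_a$, and
\[
L_a\psi=\psi-\CP_a\psi+\psi(0)
\]
has a bounded inverse $G_a$ on $\CC^j_V$ for $1\le j\le k$. Furthermore:
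\begin{enumerate}
\item[(i)] For every $\phi\in\CC^k_V$, the map $a\mapsto\scal{\phi,\mu_a}$ is $\CC^k$ on $A_0$. When $m=1$, its derivatives $\scal{\phi,\mu_a^{(n)}}$ are given for $1\le n\le k$ by the recursion
\begin{equation}\label{e:rec}
\scal{\phi,\mu_a^{(n)}}=\sum_{i=1}^n\binom ni\scal{\partial^i\CP_a\,G_a\phi,\ \mu_a^{(n-i)}} .
\end{equation}
\item[(ii)] If the system is hypoelliptic, then $a\mapsto\scal{\phi,\mu_a}$ is $\CC^k$ for every $\phi\in\widehat\CC^k_V$, and $a\mapsto\mu_a$ is $\CC^k$ in the norm of the dual of $\CC^k_V$.
\end{enumerate}
\end{theorem}

\begin{remark}
The function $G_a\phi$ solves the Poisson equation $(1-\CP_a)\psi=\phi-\scal{\phi,\mu_a}$, so \eqref{e:rec} with $n=1$ is the formula of \cite[Theorem~2.3]{HM}. That theorem concerns abstract kernels, whereas we use a smooth random map, so it is not formally a special case of ours. Its hypotheses do not yield a second derivative, even for smooth maps: see Example~\ref{ex:threshold}.
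\end{remark}

We will use repeatedly that a bounded sequence in $\CB$ has a subsequence converging weakly in $\CB$, hence in the norm of $\CB_0$. Also, by Arzel\`a--Ascoli, a bounded sequence in $\CC^1_V$ has a subsequence converging pointwise, and pointwise convergence of such a sequence is uniform on compact sets.

\begin{lemma}\label{lem:reg}
Let Assumption~\ref{ass:lyap} hold, let $0\le i\le j\le k$ and $\phi\in\CC^j_V$. Then $u(a,x)=\CP_a\phi(x)$ is $\CC^j$ on $A\times\CB$ and, locally uniformly in $a$,
\begin{equation}\label{e:reg}
\|D^iu(a,x)\|\le C\|\phi\|_jV(x)^\theta .
\end{equation}
Moreover, $a\mapsto\CP_a\phi$ is $\CC^i$ with values in $\CC^{j-i}_V$.
\end{lemma}

\begin{proof}
The chain rule gives $\|D^i(\phi\circ\Phi)\|\le C\|\phi\|_jV(\Phi)K^k$. By Assumption~\ref{ass:lyap}, this is uniformly integrable for $x$ bounded in $\CB$ and $a$ in a compact set. We may therefore differentiate under the expectation, which gives \eqref{e:reg}. By Vitali's theorem, $D^iu(a_n,x_n)\to D^iu(a,x)$ in norm whenever $a_n\to a$ and $x_n\to x$ weakly.

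Hence $D^iu(a_n,\cdot)\to D^iu(a,\cdot)$ uniformly on bounded sets. Outside a large ball, $D^iu/V$ is uniformly small by \eqref{e:reg}. So $a\mapsto\partial^\alpha\CP_a\phi$ is continuous into $\CC_V^{j-|\alpha|}$ for $|\alpha|\le j$, and the last claim follows from the fundamental theorem of calculus.
\end{proof}

The next lemma is the heart of the argument.

\begin{lemma}\label{lem:key}
Let Assumption~\ref{ass:lyap} hold and let $1\le j\le k$. Suppose that $\|\phi_n\|_j\le1$, that $\phi_n\to0$ pointwise, and that $a_n\to a\in A$.
\begin{enumerate}
\item[(a)] If Assumption~\ref{ass:contr} holds at $a$, then $\limsup_n\|\CP_{a_n}\phi_n\|_j\le\gamma$.
\item[(b)] If the system is hypoelliptic, then $\|\partial^\alpha\CP_{a_n}\phi_n\|_{j-|\alpha|}\to0$ for all $|\alpha|\le j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u_n(b,x)=\CP_b\phi_n(x)$. We have to estimate
\begin{equation}\label{e:quot}
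V(x_n)^{-1}D^iu_n(a_n,x_n)[\xi^1_n,\dots,\xi^i_n],\qquad i\le j,
\end{equation}
for arbitrary $x_n\in\CB$ and $\xi_n^l$ in the unit ball of $\R^m\times\CB$. In case (a), the first components of the $\xi^l_n$ vanish. We are free to extract subsequences.

If $\|x_n\|\to\infty$, then \eqref{e:quot} tends to zero by \eqref{e:reg}. We may thus assume that $x_n\to x$ and $\xi^l_n\to\xi^l$ weakly. Set
\[
Y_n=\Phi(a_n,x_n,w),\qquad \zeta^l_n=D\Phi(a_n,x_n,w)\xi^l_n ,
\]
and define $Y,\zeta^l$ in the same way from $a,x,\xi^l$. For every $w$, we have $Y_n\to Y$ and $\zeta_n^l\to\zeta^l$ in the norm of $\CB$. The same holds for the higher derivatives of $\Phi$ evaluated on the $\xi_n^l$.

\emph{Lower-order terms.} If functions of one variable tend to zero and have locally uniformly bounded second derivatives, then their first derivatives tend to zero. Applying this along lines, we find by induction that $D^r\phi_n(y)[e_1,\dots,e_r]\to0$ for $r<j$. By equicontinuity, the convergence is uniform for $y,e_1,\dots,e_r$ in compact sets. By uniform integrability, all terms in the chain-rule expansion of $D^iu_n$ therefore tend to zero, except possibly, for $i=j$, the term
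\begin{equation}\label{e:top}
\E\bigl(V(Y_n)\,T_n[\zeta^1_n,\dots,\zeta^j_n]\bigr),\qquad T_n=D^j\phi_n(Y_n)/V(Y_n).
\end{equation}

\emph{A weak limit.} The $T_n$ are random symmetric $j$-linear forms of norm at most $1$. Along a subsequence, $T_n[e_1,\dots,e_j]$ converges weak-$*$ in $L^\infty(\Omega)$ for all $e_l$ in a countable dense $\mathbf Q$-linear subspace of $\CB$. The limits define a random symmetric form $T$ of norm at most $1$. Approximation by simple functions gives
\begin{equation}\label{e:weak}
\E\bigl(F\,T_n[\eta_1,\dots,\eta_j]\bigr)\to\E\bigl(F\,T[\eta_1,\dots,\eta_j]\bigr)
\end{equation}
for all random $F\in\R$ and $\eta_l\in\CB$ such that $|F|\prod_l\|\eta_l\|$ is integrable.

\emph{The limit vanishes on $\CR$.} Fix $h\in\mathcal H$ and $e_2,\dots,e_j\in\CB$, and put $\psi_n=D^{j-1}\phi_n[e_2,\dots,e_j]$. Fix $w'$ and restrict to the line $w=w'+\vartheta h$. There,
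\[
\frac{d}{d\vartheta}\psi_n(Y_n)=V(Y_n)\,T_n[\partial_hY_n,e_2,\dots,e_j].
\]
Locally uniformly in $\vartheta$, we have $\psi_n(Y_n)\to0$, $V(Y_n)\to V(Y)$ and $\partial_hY_n\to\partial_hY$. The displayed derivatives are thus locally uniformly bounded, and they tend to zero in the sense of distributions. It follows that the uniformly bounded functions
\[
g_n=T_n[\partial_hY,e_2,\dots,e_j]\big/\bigl(1+\|\partial_hY\|\bigr)
\]
tend to zero weak-$*$ in $L^\infty(d\vartheta)$, for every $w'$. Since $\vartheta$ has a density and is independent of $w'$, dominated convergence gives $\E(Fg_n)\to0$ for every bounded $F$. By \eqref{e:weak}, $T[\partial_hY,e_2,\dots,e_j]=0$ almost surely.

By countability and symmetry, almost surely $T$ vanishes as soon as one of its arguments lies in $\CR=\CR(a,x,w)$. Projecting each argument onto $\CR^\perp$, we get
\[
|T[\zeta^1,\dots,\zeta^j]|\le\prod_l\dist(\zeta^l,\CR).
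\]
By uniform integrability and \eqref{e:weak}, the term \eqref{e:top} converges to $\E(V(Y)T[\zeta^1,\dots,\zeta^j])$. In case (b) this is zero. In case (a) its modulus is at most $\E(V(Y)\kappa^j)\le\gamma V(x)\le\gamma\liminf V(x_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We restrict $a$ to a compact neighbourhood of $a_0$.

\textbf{Step 1: invariant measures.} Assumption~\ref{ass:lyap} gives $\CP_aV\le\frac12V+C$. Hence $\CP_a^nV\le V+2C$, and every invariant probability measure satisfies $\scal{V,\mu}\le2C$.

For any $R$, the measures $\CP_a^*\nu$, with $\nu$ a probability measure satisfying $\scal{V,\nu}\le R$, form a tight family on $\CB$. This is because sublevel sets of $V$ are precompact in $\CB_0$, the law of $w$ is tight, and $\Phi$ is continuous. So the Ces\`aro averages of the laws $\CP_a^n(x,\cdot)$ are tight, and their limit points are invariant.

We claim that a function $\psi\in\CC^0_V$ with $\CP_{a_0}\psi=\psi$ is constant. It is almost everywhere constant for each ergodic invariant measure, hence constant on its support. By Assumption~\ref{ass:irred}, the value $c$ is the same for all of them. By ergodic decomposition, $\scal{\psi,\mu}=c$ for every invariant $\mu$. Now $\psi(x)$ equals the integral of $\psi$ against each Ces\`aro average started at $x$. Since $|\psi|=|\CP_{a_0}\psi|\le CV^\theta$, we may pass to the limit and obtain $\psi(x)=c$.

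\textbf{Step 2: inverting $L_a$.} Fix $1\le j\le k$. For $t\in[0,1]$ let $L_{a,t}\psi=\psi-t\CP_a\psi+t\psi(0)$. We show that $\|L_{a,t}\psi\|_j\ge c\|\psi\|_j$, uniformly in $t$ and in $a$ near $a_0$.

If not, there are $a_n\to a_0$, $t_n\to t$ and $\psi_n$ with $\|\psi_n\|_j=1$ and $\|L_{a_n,t_n}\psi_n\|_j\to0$. We may assume that $\psi_n\to\psi\in\CC^0_V$ uniformly on compact sets. By uniform integrability, $L_{a_0,t}\psi=0$. If $t<1$, iterating this identity shows that $\psi$ is constant. If $t=1$, integrating it against an invariant measure gives $\psi(0)=0$, so $\psi$ is constant by Step~1. As $L_{a_0,t}$ fixes constants, $\psi=0$ in both cases. Lemma~\ref{lem:key}(a) now gives the contradiction
\[
1=\|\psi_n\|_j\le\|\CP_{a_n}\psi_n\|_j+o(1)\le\gamma+o(1).
\]

Since $L_{a,0}$ is the identity, the method of continuity shows that $L_a=L_{a,1}$ is invertible on $\CC^j_V$, with $G_a$ uniformly bounded on a neighbourhood $A_0$ of $a_0$. Integrating $L_aG_a\phi=\phi$ against any invariant probability measure $\mu_a$ gives
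\begin{equation}\label{e:mu}
\scal{\phi,\mu_a}=(G_a\phi)(0),\qquad\phi\in\CC^1_V .
\end{equation}
As $\CC^1_V$ separates measures, $\mu_a$ is unique.

Tightness and uniqueness imply that $\mu_b\to\mu_a$ weakly as $b\to a$. For $\phi\in\CC^0_V$, write
\[
\scal{\phi,\mu_b-\mu_a}=\scal{(\CP_b-\CP_a)\phi,\mu_b}+\scal{\CP_a\phi,\mu_b-\mu_a}.
\]
Both terms tend to zero by Lemma~\ref{lem:reg}, because $\scal{V,\mu_b}$ is bounded and $|\CP_a\phi|\le CV^\theta$. So $a\mapsto\scal{\phi,\mu_a}$ is continuous for every $\phi\in\CC^0_V$.

\textbf{Step 3: differentiability.} The resolvent identity and \eqref{e:mu} give
\begin{equation}\label{e:res}
G_b-G_a=G_b(\CP_b-\CP_a)G_a,\qquad \scal{\phi,\mu_b-\mu_a}=\scal{(\CP_b-\CP_a)G_a\phi,\mu_b}.
\end{equation}
Together with Lemma~\ref{lem:reg} and Step~2, this has three consequences, where $\partial$ is any first-order partial derivative in $a$:
\begin{itemize}
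\item $G_a$ is strongly continuous on $\CC^j_V$ for $1\le j\le k$;
\item $G_a$ is strongly differentiable from $\CC^j_V$ to $\CC^{j-1}_V$ for $2\le j\le k$, with $\partial G_a=G_a\,\partial\CP_a\,G_a$;
\item $\partial\scal{\phi,\mu_a}=\scal{\partial\CP_a\,G_a\phi,\mu_a}$ for $\phi\in\CC^1_V$.
\end{itemize}

Now let $a\mapsto f_a$ be $\CC^i$ with values in $\CC^{k-i}_V$ for every $0\le i\le k$. Consider expressions of the form
\begin{equation}\label{e:word}
\bigl\langle\partial^{\alpha_1}\CP_a\,G_a\cdots\partial^{\alpha_r}\CP_a\,G_a\,\partial^\beta f_a,\ \mu_a\bigr\rangle,\qquad r\ge0,\quad|\alpha_l|\ge1,
\end{equation}
and call $n=|\beta|+\sum_l|\alpha_l|$ their order. Each factor $G_a$ acts on a space $\CC^j_V$ with $j\ge k-n+1$, and $\mu_a$ acts on $\CC_V^{k-n}$. So \eqref{e:word} is continuous in $a$ if $n\le k$. If $n<k$, there is one derivative to spare in every factor. The product rule for locally bounded, strongly continuous families then shows that each partial derivative of \eqref{e:word} exists and is a finite sum of expressions of order $n+1$.

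By induction, $a\mapsto\scal{f_a,\mu_a}$ is $\CC^k$, and
\begin{equation}\label{e:bound}
|\partial^\alpha\scal{f_a,\mu_a}|\le C\max_{|\beta|\le k}\|\partial^\beta f_a\|_{k-|\beta|},\qquad|\alpha|\le k .
\end{equation}
Taking $f_a=\phi$ proves the first part of (i). For \eqref{e:rec}, expand $(\CP_b-\CP_a)G_a\phi$ in $\CC^0_V$ to order $n$ in $b-a$ and insert this in the second identity of \eqref{e:res}. The $i$th coefficient lies in $\CC_V^{n-i}$, so its integral against $\mu_b$ can be expanded to order $n-i$. Comparing the coefficients of $(b-a)^n$ gives the claim.

\textbf{Step 4: the hypoelliptic case.} Let $\phi_n$ be bounded in $\CC^k_V$ and converge pointwise to $\phi$. Lemma~\ref{lem:key}(b), applied to differences, shows that
\[
\|\partial^\beta\CP_a(\phi_n-\phi_l)\|_{k-|\beta|}\to0\qquad\text{as }n,l\to\infty,
\]
locally uniformly in $a$. Since $\scal{\phi_n,\mu_a}=\scal{\CP_a\phi_n,\mu_a}$, the bound \eqref{e:bound} shows that these functions of $a$ form a Cauchy sequence in $\CC^k_{\rm loc}(A_0)$. Their limit is $\scal{\phi,\mu_a}$ by dominated convergence.

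The same argument shows that the functions $a\mapsto\scal{\phi,\mu_a}$ with $\|\phi\|_k\le1$ form a precompact subset of $\CC^k_{\rm loc}(A_0)$. Their derivatives up to order $k$ are therefore equicontinuous, which means that $a\mapsto\mu_a$ is $\CC^k$ in norm.
\end{proof}

\section{Domain of applicability}\label{sec:domain}

In \cite[Theorem~3.2]{HM}, the spectral gap is deduced from a Lyapunov structure, an irreducibility condition that implies our Assumption~\ref{ass:irred}, and the gradient bound
\begin{equation}\label{e:grad}
\|D\CP_a\phi\|^2\le\eps\,U_1^2\,\CP_a\|D\phi\|^2+C_\eps U_2^2\,\CP_a\phi^2,\qquad\eps>0,\quad\phi\in\CC^1_b(\CB).
\end{equation}
Although \eqref{e:grad} involves only first derivatives, it gives response to all orders when $\Phi$ is smooth. No information about $\CR$ is needed. Write $\bar V(y)=\sup_{\|y'-y\|\le1}V(y')$.

\begin{theorem}\label{thm:grad}
Suppose that $\Phi$ is smooth, that Assumption~\ref{ass:lyap} holds for every $k$ with $\bar V(\Phi)$ in place of $V(\Phi)$, and that Assumption~\ref{ass:irred} holds. Suppose also that \eqref{e:grad} holds uniformly in $a\in A$, with $U_1,U_2$ bounded on bounded sets. Then $\mu_a$ is unique for $a$ near $a_0$, and $a\mapsto\scal{\phi,\mu_a}$ is $\CC^\infty$ there for every $\phi\in\bigcap_k\CC^k_V$.
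\end{theorem}

\begin{proof}
By truncation, \eqref{e:grad} extends to $\phi\in\CC^1_V$. Let $\|\phi_n\|_1\le1$, $\phi_n\to0$ pointwise, and $a_n\to a$. For bounded $x_n$, the sequence $\CP_{a_n}\|D\phi_n\|^2(x_n)$ is bounded, and $\CP_{a_n}\phi_n^2(x_n)\to0$ because $p>2$. Using \eqref{e:grad} on bounded sets and \eqref{e:reg} outside them, we get $\|\CP_{a_n}\phi_n\|_1\to0$.

This replaces Lemma~\ref{lem:key}(a) for $j=1$. So Steps~1 and~2 give uniqueness, and invertibility of $L_a$ on $\CC^1_V$, for $a$ in a neighbourhood $A_0$ of $a_0$. Next, every bounded sequence in $\CC^1_V$ has a pointwise convergent subsequence, along which $\CP_a\phi_n$ is Cauchy in $\CC^1_V$, locally uniformly in $a$. Hence $\CP_a$ is compact on $\CC^1_V$ and, in view of Lemma~\ref{lem:reg}, norm continuous in $a$.

Fix $j\ge2$ and consider the real interpolation space $X=(\CC^1_V,\CC^{j+1}_V)_{1-1/j,\,1}$. By Cwikel's theorem \cite{Cw}, an operator that is bounded on both spaces of a couple and compact on one of them is compact on the real interpolation spaces. So $\CP_a$ is compact on $X$. It is also norm continuous on $X$, being norm continuous on $\CC^1_V$ and locally bounded on $\CC^{j+1}_V$. Since $L_a$ is injective on $X\subset\CC^1_V$, the Fredholm alternative shows that $G_a$ is bounded on $X$, locally uniformly in $a\in A_0$.

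The Landau--Kolmogorov inequality along segments of unit length, together with polarisation, gives
\[
\|\psi\|_{\CC^j_{\bar V}}\le C\|\psi\|_1^{1/j}\|\psi\|_{j+1}^{1-1/j}.
\]
Therefore $X$ embeds continuously in $\CC^j_{\bar V}$ \cite[Section~3.5]{BL}. As in Lemma~\ref{lem:reg}, $\CP_a$ maps $\CC^j_{\bar V}$ boundedly into $\CC^j_V$. From $G_a\phi=\phi+\CP_aG_a\phi-(G_a\phi)(0)$, we conclude that $G_a\colon\CC^{j+1}_V\to\CC^j_V$ is locally bounded on $A_0$, for every $j$. Step~3 now applies on $\bigcap_k\CC^k_V$, where the loss of one derivative in each factor $G_a$ is harmless.
\end{proof}

The next two examples show that Theorem~\ref{thm:main} is sharp in two respects.

\begin{example}[The condition $\gamma<1$]\label{ex:threshold}
On $\CB=\mathbf C$, let $g(z)=2z^2/(1+|z|^2)$, so that $|g|\le2$ and $\|Dg\|\le2$. Let
\[
\Phi(a,z,w)=e^{ia}\bigl(wg(z)+1-w\bigr),
\]
where $w=1$ with probability $2^{-k}$ and $w=0$ otherwise. Take $\mathcal H=\emptyset$ and $V(z)=1+(|z|-2)_+$. Assumptions~\ref{ass:lyap} and~\ref{ass:irred} hold for all $a$, and so does Assumption~\ref{ass:contr} with $\gamma=1$. Conditioning on the last time at which $w=0$ gives
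\[
\scal{\operatorname{Re}z,\mu_a}=(1-2^{-k})\sum_{n\ge0}2^{-kn}\cos\bigl((2^{n+1}-1)a\bigr).
\]
This function is not $\CC^k$, since the Fourier coefficients of its $k$th derivative do not tend to zero.

For $k=2$, we have $\|D\CP_a^n\phi\|\le2^{-n}\sup_{|z|\le2}\|D\phi(z)\|$. The assumptions of \cite[Theorem~2.3]{HM}, which concern a single time, thus hold for a power of $\CP_a$. Nevertheless the response is not $\CC^2$.
\end{example}

\begin{example}[The class of observables]\label{ex:obs}
On $\CB=\Omega=\ell^2$, let $\Phi(a,x,w)_n=2^{-n}a+w_n$, where the $w_n$ are independent centred Gaussians of standard deviation $2^{-n^2}$. This system is hypoelliptic and satisfies our assumptions with $V=1+\|x\|^2$. Put $\lambda_n=2^{n^2-n}$ and
\[
\phi(x)=\sum_{n\ge1}\lambda_n^{-k}\cos(2^{n^2}x_n).
\]
For $r<k$, the $n$th term has $\CC^r$ H\"older norm $O(2^{(r-k)n^2+kn})$. So $\phi\in\CC^{k-1,\alpha}$ for every $\alpha<1$. However,
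\[
\scal{\phi,\mu_a}=e^{-1/2}\sum_{n\ge1}\lambda_n^{-k}\cos(\lambda_na)
\]
is not $\CC^k$, for the same reason as before. Thus $\CC^{k-1,1}$ cannot be replaced by any larger H\"older class in Theorem~\ref{thm:main}(ii).
\end{example}

\section{Application to stochastic differential equations}\label{sec:SDE}

As in \cite[Section~4]{HM}, consider on $\R^d$ the equation
\begin{equation}\label{e:SDE}
dx=\N(x)\,dt+\Sigma\,dW,\qquad\N(x)=\sum_{j=0}^N\N_j(x,\dots,x).
\end{equation}
Here $N\ge1$, the $\N_j$ are symmetric $j$-linear maps, and $W$ is a Brownian motion in $\R^M$. Let $\K$ be the set of pairs $a=(\N,\Sigma)$ that satisfy the following two conditions.

\begin{assumption}\label{ass:coer}
There are $c,C>0$ such that $\scal{x,\N(x)}\le C-c|x|^N$ for all $x$.
\end{assumption}

\begin{assumption}\label{ass:hor}
The only subspace of $\R^d$ that contains the range of $\Sigma$ and is stable under $\N_N$ is $\R^d$.
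\end{assumption}

Put $Q_j(x)=\scal{x,\N_j(x,\dots,x)}$. Comparing $x$ with $-x$ shows that Assumption~\ref{ass:coer} has the following meaning. For odd $N$, the form $Q_N$ is negative away from $0$. For even $N$, one has $Q_N\equiv0$ and $Q_{N-1}$ is negative away from $0$. Assumption~\ref{ass:hor} is a rank condition. So $\K$ is open in the space of all coefficients if $N$ is odd, and in the linear subspace $\{Q_N\equiv0\}$ if $N$ is even. Derivatives are taken within that space.

\begin{theorem}\label{thm:SDE}
For every $a\in\K$, equation \eqref{e:SDE} has a unique invariant probability measure $\mu_a$. If $\phi$ is of class $\CC^{k-1,1}$ with growth $O(e^{\delta R^2})$ for every $\delta>0$, then $a\mapsto\scal{\phi,\mu_a}$ is $\CC^k$ on $\K$. Moreover, the density of $\mu_a$ is a $\CC^\infty$ function on $\K\times\R^d$.
\end{theorem}

\begin{remark}
Theorem~4.4 of \cite{HM} is the case $k=1$, for $\CC^1$ observables, on the subset of $\K$ where the equation is approximately controllable. That subset can be smaller than $\K$. The system $dx=-(x+xy)\,dt+dW$, $dy=(x^2-y)\,dt$ belongs to $\K$ but preserves $\{y\ge0\}$.
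\end{remark}

We begin with a standard a priori bound, which also serves in the next section. Call a random variable $F(a,x)$ \emph{tame} if $\E|F|^p\le C_{p,\eps}\exp(\eps\|x\|_{\CB_0}^2)$ for all $p,\eps>0$, locally uniformly in $a$. Sums and products of tame variables are tame.

\begin{lemma}\label{lem:tame}
Let $x_t$ be a continuous adapted process in a Hilbert space $\CB_0$, started at $x$. Suppose that, locally uniformly in $a$,
\[
d\|x_t\|^2\le(C-cZ_t)\,dt+dM_t,\qquad Z_t\ge\|x_t\|^2,\qquad d\scal M_t\le C\|x_t\|^2dt ,
\]
where $M$ is a continuous local martingale. Then $\sup_{t\le1}\|x_t\|$, $\int_0^1Z_t\,dt$ and $\exp\int_0^1Z_t^\beta\,dt$, for $\beta<1$, are tame. Furthermore, for $a$ in a compact set there is $\theta<1$ such that, for all sufficiently small $\eta>0$ and every tame $F$,
\[
\bigl(\E\,|e^{\eta\|x_1\|^2}F|^3\bigr)^{1/3}\le C_{\eta,F}\,e^{\theta\eta\|x\|^2}.
\]
\end{lemma}

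\begin{proof}
Let $\eta\le c/(2C)$ and $\eta_t=\eta e^{c(t-1)/4}$. By It\^o's formula,
\[
\exp\Bigl(\eta_t\|x_t\|^2+\frac c2\int_0^t\eta_sZ_s\,ds-C\eta t\Bigr)
\]
is a supermartingale on $[0,1]$. Since $\eta$ may be arbitrarily small and $Z^\beta\le\eps Z+C_\eps$, tameness follows from this and the maximal inequality. We also get $\E e^{\eta\|x_1\|^2}\le C'\exp(e^{-c/4}\eta\|x\|^2)$. The last claim then follows by Cauchy--Schwarz, for any $\theta\in(e^{-c/4},1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SDE}]
Let $\Omega$ be the space of continuous paths on $[0,1]$ starting at $0$. The solution exists for every $W\in\Omega$. Indeed, on an interval where $z=\Sigma(W_t-W_{t_0})$ is small enough, $v=x-z$ satisfies
\[
\scal{v,\dot v}\le C-c|x|^N+C|z|(1+|x|^N)\le C',
\]
and finitely many such intervals cover $[0,1]$. The time-one map $\Phi$ is smooth, because $x-\Sigma W$ solves an ODE depending polynomially on $(a,W)$.

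\emph{Assumption~\ref{ass:lyap}.} Lemma~\ref{lem:tame} applies with $Z=1+|x|^{\max(N,2)}$. Since $\|D\N(x)\|\le CZ^{1-1/N}$, the propagator of the linearised equation has a tame bound, uniformly on $[0,1]$. Each derivative of $x-\Sigma W$ in $(a,x_0)$ solves the linearised equation with a source that is polynomial in $x$, $W$ and derivatives of lower order. By induction, all of them are tame. So Assumption~\ref{ass:lyap} holds locally in $a$, for every $k$, with $V=e^{\eta|x|^2}$ and $\eta$ small.

\emph{Hypoellipticity.} Bracketing $\N$ with constant vector fields $y_1,\dots,y_N$ gives a nonzero multiple of $\N_N(y_1,\dots,y_N)$. So Assumption~\ref{ass:hor} implies the parabolic H\"ormander condition. Under that condition the Malliavin matrix is almost surely invertible \cite[Section~2.3]{Nu}. This statement is local, so it applies to any non-exploding equation with smooth coefficients. Thus $\CR=\R^d$ almost surely.

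\emph{Assumption~\ref{ass:irred}.} We use a scaling argument, in the spirit of \cite{JK}. For $0<\eps\le1$, the substitution $x(t)=\eps^{-1}z(\eps^{1-N}t)$ turns \eqref{e:SDE} into
\[
z(\tau)=z_0+\int_0^\tau\sum_{j=0}^N\eps^{N-j}\N_j(z,\dots,z)\,d\tau'+\Sigma U(\tau),\qquad z_0=\eps x(0),
\]
where $U(\tau)=\eps W(\eps^{N-1}\tau)$. Write $\Psi(\eps,z_0,U)=z(1)$.

At $\eps=0$ the drift is $\N_N$, which satisfies the same bracket condition, and $Q_N\le0$. So for almost every Brownian path $U_*$, the solution from $z_0=0$ exists on $[0,1]$ and $D_U\Psi(0,0,U_*)$ is onto. Fix such a path and set $z_*=\Psi(0,0,U_*)$. The map $\Psi$ is smooth near $(0,0,U_*)$. By the implicit function theorem, for all small $(\eps,z_0)$ there is a path $U$ with $\Psi(\eps,z_0,U)=z_*$.

Given $x,y\in\R^d$, we can therefore choose $\eps$ so small that both are steered exactly to $z_*/\eps$ at time $\eps^{N-1}\le1$. Keeping $W$ constant afterwards, both reach the same point at time $1$. As Wiener measure has full support, this point lies in the supports of both $\CP_a(x,\cdot)$ and $\CP_a(y,\cdot)$, and Remark~\ref{rem:supp} applies.

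Theorem~\ref{thm:main}(ii) and Remark~\ref{rem:lip} now give the first two claims. (The unique invariant measure of $\CP_a$ is invariant for the whole semigroup, since the semigroup commutes with $\CP_a$.)

\emph{The density.} For $\chi\in\CC^\infty_c(\R^d)$, let $g(a,\xi)=\int\chi(x)e^{i\xi\cdot x}\mu_a(dx)$. By \eqref{e:bound}, we have $|\partial^\alpha g|\le C_\alpha(1+|\xi|)^{|\alpha|}$, locally uniformly in $a$.

On the other hand, $\mu_a$ is annihilated by the adjoint $\mathcal L_a^*$ of the generator, and so has a smooth density by H\"ormander's theorem. The local subelliptic estimates
\[
\|\chi u\|_{H^{r+\sigma}}\le C\bigl(\|\chi'\mathcal L_a^*u\|_{H^r}+\|\chi'u\|_{H^r}\bigr),\qquad \chi'=1\text{ near }\supp\chi,
\]
hold with $\sigma>0$ and $C$ independent of $a$ in a compact subset of $\K$, because the bracket condition is uniform there \cite[Theorem~B.1]{CHT}. Iterating them from $r<-d/2$ gives $|g|\le C_n(1+|\xi|)^{-n}$ for all $n$, locally uniformly in $a$.

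Interpolating in $a$ between orders $0$ and $2|\alpha|$ shows that every $\partial^\alpha g$ decays rapidly in $\xi$. Fourier inversion concludes the proof.
\end{proof}

The theorem cannot be improved to analyticity. This is so even for a quadratic, energy-conserving nonlinearity, non-degenerate noise and a linear observable.

\begin{proposition}\label{prop:nonan}
For $a,b\in\R$, consider on $\R\times\mathbf C\times\mathbf C$ the system
\[
dx=-x\,dt+dW_1,\qquad dz=(iax-1)z\,dt+dW_2,\qquad du=\bigl((ib\operatorname{Re}z-1)u+1\bigr)dt+dW_3 ,
\]
driven by a standard Brownian motion in $\R^5$. It belongs to $\K$ with $N=2$ and is controllable. The stationary mean $m(a,b)$ of $\operatorname{Re}u$ is smooth, but it is not analytic at $(0,0)$.
\end{proposition}

\begin{proof}
The first claims are immediate, since $Q_2\equiv0$ and $\Sigma$ is the identity. Consider the stationary solution. Conditionally on $x$, the process $\operatorname{Re}z$ is centred Gaussian, and $\int_0^t\operatorname{Re}z$ has variance
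\[
S_t=\frac12\int_0^t\!\!\int_0^te^{-|s-r|}\cos\Bigl(a\int_r^sx\Bigr)\,dr\,ds\le t .
\]
Solving for $u$ gives $m(a,b)=\int_0^\infty e^{-t}\,\E e^{-b^2S_t/2}\,dt$. Hence
\[
(-1)^n\partial_b^{2n}m(a,0)=(2n-1)!!\int_0^\infty e^{-t}\,\E S_t^n\,dt .
\]
Now $\prod_{l\le n}\cos(a\xi_l)=2^{-n}\sum_\pm\cos(a\sum_l\pm\xi_l)$, and $\E\cos(a\xi)=e^{-a^2v/2}$ for a centred Gaussian $\xi$ of variance $v$. So the last integral equals $\int e^{-a^2v/2}\pi_n(dv)$, for a positive measure $\pi_n$ that has all moments and does not depend on $a$.

Keep only the contribution of $t\in[3,4]$, $r_l\in[0,1]$, $s_l\in[2,3]$, with all signs positive. Since $x$ has a positive covariance function, the variance of $\sum_l\int_{r_l}^{s_l}x$ is then at least $n^2\operatorname{Var}\int_1^2x$. Thus $\pi_n([cn^2,\infty))\ge c^n$ for some $c>0$, and
\[
|\partial_a^{4n}\partial_b^{2n}m(0,0)|\ge(2n-1)!!\,(4n-1)!!\,c^n(cn^2)^{2n}\ge c_1^n\,n^{7n}.
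\]
Analyticity would require the upper bound $C^n(6n)!\le C_1^n\,n^{6n}$.
\end{proof}

\section{Application to the Navier--Stokes equations}\label{sec:NS}

Let $H^r$ be the Sobolev spaces of mean-zero functions on the torus $\R^2/2\pi\Z^2$. In this section $\|\cdot\|_r$ denotes their norms. Let $(e_l)_{l\in\Z^2\setminus\{0\}}$ be the real Fourier basis of sines and cosines. We consider the vorticity equation
\begin{equation}\label{e:NS}
d\omega=\bigl(\nu\Delta\omega-B(\omega,\omega)+f\bigr)dt+\sum_{l\in\CZ}q_le_l\,dW_l,\qquad B(u,v)=(\nabla^\perp\Delta^{-1}u)\cdot\nabla v .
\end{equation}

\begin{assumption}\label{ass:modes}
The set $\CZ=-\CZ$ is finite, generates $\Z^2$, and contains two vectors of different lengths.
\end{assumption}

For instance, $\CZ=\{\pm(1,0),\pm(1,1)\}$ is allowed. Write $\tilde B(u,v)=B(u,v)+B(v,u)$. We use Assumption~\ref{ass:modes} only through the following known consequence \cite[Section~4]{HM06}, \cite[Section~3]{MP}.
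\begin{itemize}
\item[(S)] Suppose that a linear space contains $e_l$ for all $l\in\CZ$, and contains $\tilde B(e_l,e_j)$ for all $l\in\CZ$ whenever it contains $e_j$. Then it contains every $e_j$.
\end{itemize}

\begin{theorem}\label{thm:NS}
Let Assumption~\ref{ass:modes} hold and let $s\ge1$ be an integer. Let $\nu>0$, $q\in(\R\setminus\{0\})^{\CZ}$ and $f\in H^s$ depend smoothly on $a\in A$. Then \eqref{e:NS} has a unique invariant probability measure $\mu_a$. If $\phi\colon H^s\to\R$ is of class $\CC^{k-1,1}$ with polynomial growth, then $a\mapsto\scal{\phi,\mu_a}$ is $\CC^k$ on $A$.
\end{theorem}

\begin{remark}
Uniqueness is known \cite{HM06,GHM}; the new statement is the regularity. It shows, for example, that the mean energy, the mean enstrophy and all correlation functions of the velocity are $\CC^\infty$ in the viscosity on $(0,\infty)$. The force $f$ and its variations need not lie in the range of the noise. We do not know whether these particular functions are analytic.
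\end{remark}

\begin{proof}
We apply Theorem~\ref{thm:main}(ii) to the time-one map, with $\CB=H^s$, $\CB_0=H^0$ and $\Omega$ the space of continuous paths starting at $0$. The weight is $V(x)=e^{\eta\|x\|_0^2}+\|x\|_s^R$, where $R\ge1$ is at least the degree of growth of $\phi$.

Put $z=\sum_lq_le_lW_l$ and $v=\omega-z$. Then
\begin{equation}\label{e:v}
\partial_tv=\nu\Delta v+g,\qquad g=\nu\Delta z+f-B(v+z,v+z),\qquad v(0)=x .
\end{equation}
Let $E_r(\tau)$ be the space of $v\in L^2([\tau,1],H^{r+1})$ with $\partial_tv\in L^2([\tau,1],H^{r-1})$. It embeds in $\CC([\tau,1],H^r)$. By the classical theory, \eqref{e:v} has a unique solution in $E_0(0)$ for every $W\in\Omega$ and $x\in H^0$. Sobolev multiplication and interpolation give
\begin{gather}
\|B(u,v)\|_{r-1/2}\le C\|u\|_r\|v\|_{r+1}\qquad(r\ge0),\label{e:B1}\\
\scal{B(u,y),y}=0,\qquad|\scal{B(y,u),y}|\le\tfrac\nu4\|y\|_1^2+C\|u\|_1^{4/3}\|y\|_0^2 .\label{e:B2}
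\end{gather}

\emph{Assumption~\ref{ass:lyap}.} Lemma~\ref{lem:tame} applies with $Z=1+\|\omega\|_1^2$. With \eqref{e:B1}, it shows that $\|v\|_{E_0(0)}$ is tame. View \eqref{e:v} as the vanishing of a smooth map
\[
E_0(0)\times A\times H^0\times\Omega\to L^2([0,1],H^{-1})\times H^0 .
\]
By \eqref{e:B1} and \eqref{e:B2}, its derivative in $v$ is invertible. The norm of the inverse is bounded by a polynomial in $\|v\|_{E_0(0)}$, $\sup|W|$ and $\exp(C\int_0^1\|\omega\|_1^{4/3})$, so it is tame. By the implicit function theorem, $v\in E_0(0)$ is a smooth function of $(a,x,W)$. By repeated differentiation, all its derivatives in $(a,x)$ are tame.

Suppose that the same is true in $E_r(\tau)$, for some $r<s$. By \eqref{e:B1}, it is then true for $g$ in $L^2([\tau,1],H^{r-1/2})$. Let $\tau'>\tau$, and let $\chi$ be a smooth function of time that vanishes near $\tau$ and equals $1$ on $[\tau',1]$. Then $\chi v$ solves the heat equation with zero initial datum and source $\chi g+\chi'v$. The solution operator of that equation is bounded from $L^2([\tau,1],H^{r-1/2})$ to $E_{r+1/2}(\tau)$ and is smooth in $\nu$. So the statement holds in $E_{r+1/2}(\tau')$.

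After $2s$ steps, it holds in $E_s(\tau)$ for every $\tau>0$. In particular, $\Phi$ is smooth with values in $H^s$, and $\|\Phi\|_s$ and $K$ are tame. Lemma~\ref{lem:tame} now gives Assumption~\ref{ass:lyap}, locally in $a$, for small $\eta$.

\emph{Hypoellipticity.} We recall the argument of Mattingly and Pardoux \cite[Section~3]{MP}, to check that it covers $H^s$ and general $f$. Fix a path $W$ whose quadratic covariations along dyadic partitions are $\delta_{lj}t$; almost every path has this property. Let $J_{t,1}$ be the propagator of the linearised equation. For $t<1$ it maps $H^0$ into $H^s$, by the bootstrap above.

Suppose that $\ell\in(H^s)^*$ annihilates $\CR$, and set $\rho(t)=J_{t,1}^*\ell$. On compact subintervals of $(0,1)$, the function $\rho$ solves the adjoint equation and has the regularity of $E_0$. Since
\[
\ell(\partial_h\Phi)=\sum_lq_l\int_0^1\scal{\rho(t),e_l}\,\dot h_l(t)\,dt ,
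\]
we have $\scal{\rho,e_l}\equiv0$ on $(0,1)$ for $l\in\CZ$. If $\scal{\rho,e_j}\equiv0$, then differentiating in time gives
\[
\scal{\rho,\nu\Delta e_j-\tilde B(v,e_j)}-\sum_{l\in\CZ}q_lW_l\,\scal{\rho,\tilde B(e_l,e_j)}\equiv0 .
\]
As $v\in E_1(\tau)$ for all $\tau>0$, every pairing here is locally absolutely continuous in time. The quadratic variation of the left side is therefore $\int\sum_lq_l^2\scal{\rho,\tilde B(e_l,e_j)}^2dt$. It must vanish, so $\scal{\rho,\tilde B(e_l,e_j)}\equiv0$ for all $l\in\CZ$. By (S), $\rho\equiv0$ on $(0,1)$.

Finally, $v\in E_s(1/2)$, so the $H^s$ energy estimate based on \eqref{e:B1} shows that $J_{t,1}e_j\to e_j$ in $H^s$ as $t\uparrow1$. Hence $\ell(e_j)=0$ for all $j$, and $\CR=H^s$.

\emph{Assumption~\ref{ass:irred}.} We use the method of Agrachev and Sarychev \cite{AS}, in the scaling form of \cite{GHM}. Suppose that $\bar\omega$ solves \eqref{e:NS}, with the same path $W$ as $\omega$, up to an error $\mathcal E\,dt$. By \eqref{e:B2},
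\begin{equation}\label{e:stab}
\|\omega(t)-\bar\omega(t)\|_0\le\exp\Bigl(C\int_0^t\|\bar\omega\|_1^{4/3}\Bigr)\Bigl(\|\omega(0)-\bar\omega(0)\|_0+\int_0^t\|\mathcal E\|_0\Bigr).
\end{equation}
Let $\mathcal T$ be the set of trigonometric polynomials $e$ such that, for all $x\in H^0$ and $r\in\R$, a suitable path steers $x$ arbitrarily close to $x+re$ in arbitrarily short time. By concatenation of paths and continuity in the initial condition, $\mathcal T$ is a linear space.

Below, $x'$ is a smooth approximation of $x$. Taking $W$ linear and $\bar\omega=x'+(t/\tau)re_l$ in \eqref{e:stab}, and letting $\tau\to0$, shows that $e_l\in\mathcal T$ for $l\in\CZ$. Next, let $e\in\mathcal T$ and take $W=0$ and
\[
\bar\omega=x'+\lambda e-\lambda^2tB(e,e),\qquad0\le t\le\lambda^{-2}.
\]
Both $\|\bar\omega\|_1$ and $\|\mathcal E\|_0$ are $O(\lambda)$. So for large $\lambda$, the solution from $x+\lambda e$ is close to $x+\lambda e-B(e,e)$ at time $\lambda^{-2}$. Shifting by $\lambda e$ before and by $-\lambda e$ afterwards, we can steer $x$ close to $x-B(e,e)$ in short time.

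Since $B(e_j,e_j)=0$ for all $j$, the choice $e=e_l-re_j$ gives $-B(e,e)=r\tilde B(e_l,e_j)$. By (S), $\mathcal T$ contains all trigonometric polynomials. In particular, every $x$ can be steered arbitrarily close to $0$ in arbitrarily short time. Now keep $W$ constant until time $1$. The solution depends continuously on its initial condition as an element of $\CC([\frac12,1],H^s)$, so we end up arbitrarily close to $\Phi(a,0,0)$ in $H^s$. This point therefore lies in the support of every $\CP_a(x,\cdot)$, and Remark~\ref{rem:supp} applies.

All hypotheses of Theorem~\ref{thm:main}(ii) hold at every $a_0\in A$, and $\phi\in\widehat\CC^k_V$ by Remark~\ref{rem:lip}. This concludes the proof.
\end{proof}

\end{document}
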